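\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{lmodern,amsmath,amsthm,amssymb}

\newcommand{\ra}{\rightarrow}
\newcommand{\la}{\leftarrow}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\MM}{\mathbb M}
\DeclareMathOperator{\Forb}{Forb}
\DeclareMathOperator{\Aut}{Aut}
\newenvironment{subproof}{\par\noindent{\it Proof}.\ }{\hfill$\lozenge$\par\medskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{\bf $\chi$-bounded families of oriented graphs\\ without half graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
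\maketitle

\begin{abstract}
The Gy\'arf\'as--Sumner conjecture predicts that a graph with bounded clique
number and large chromatic number contains every small tree as an induced
subgraph. The analogue for oriented graphs is false, and Aboulker et al.\ asked
which sets of forbidden induced subdigraphs define $\chi$-bounded classes. We
prove that an oriented graph of large chromatic number contains, as an induced
subdigraph, a large tournament, or a large half graph, or every small oriented
tree, or the line digraph of every small oriented tree. No outcome can be
omitted. This answers the question for every finite set that excludes a half
graph: such a set defines a $\chi$-bounded class if and only if it contains an
oriented forest and the line digraph of an oriented forest. We then determine
exactly which digraphs made of sources and sinks can replace the half graph in
this criterion.
\end{abstract}

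\section{Introduction}

Which induced subdigraphs must be present in an oriented graph whose chromatic
number is much larger than its clique number? For a set $\cF$ of (oriented)
graphs, let $\Forb(\cF)$ be the class of (oriented) graphs with no induced copy
of a member of $\cF$. A class is \emph{$\chi$-bounded} if the chromatic number
of its members is bounded by a function of their clique number. By the theorem
of Erd\H{o}s~\cite{Erd59} on graphs of large girth, a finite set $\cF$ can
define a $\chi$-bounded class only if it contains a forest. For undirected
graphs, this is believed to be the only obstruction.

\begin{conjecture}[Gy\'arf\'as~\cite{Gya75} and Sumner~\cite{Sum81}]\label{conj:GS}
For every tree $T$, the class $\Forb(T)$ is $\chi$-bounded.
\end{conjecture}

The published results restrict the tree, restrict the host graph, or weaken the
bound. Here are some of them.
\begin{itemize}
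\item The conjecture holds for paths~\cite{Gya87}, for trees of radius
two~\cite{KiPe94} and for subdivided stars~\cite{Sco97}.
\item It holds for all trees among graphs with no induced $K_{n,n}$
(see~\cite{KiPe94,KiRo96}). Adenwalla et al.~\cite{ABH+26} proved it for the
nearly full set-defined classes, and left open the case of arbitrary
set-defined classes.
\item Bierbaumer and Buci\'c~\cite{BiBu26} proved that a graph in $\Forb(T)$
with bounded clique number has chromatic number at most polylogarithmic in its
order.
\end{itemize}

For oriented graphs, forbidding a forest is not enough. Let $P^+(3)$ be the path
$\ra\ra\ra$ and let $P^+(1,1,1)$ be the path $\ra\la\ra$. Kierstead and
Trotter~\cite{KiTr92} showed that $\Forb(P^+(3))$ is not $\chi$-bounded, and
Gy\'arf\'as observed that shift graphs do the same for $P^+(1,1,1)$
(see~\cite{ABB+18}). Aboulker et al.~\cite{ABB+18} asked for which sets $\cF$
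of oriented graphs, and in particular for which sets of orientations of a tree,
the class $\Forb(\cF)$ is $\chi$-bounded. Their conjectures on oriented stars
and on the other orientations of $P_4$ were proved by Chudnovsky, Scott and
Seymour~\cite{CSS19}. For arbitrary oriented trees, the closest result to ours
is due to Kierstead and R\"odl~\cite{KiRo96}: the class $\Forb(DK_{n,n},T)$ is
$\chi$-bounded for every oriented tree $T$, where $DK_{n,n}$ is $K_{n,n}$ with
all arcs going from one side to the other.

In this paper we solve the problem of~\cite{ABB+18} for all finite sets that
exclude a half graph. The other members of the set are arbitrary, and may
contain cycles.

\subsection{Trees and line digraphs of trees}

The \emph{line digraph} $L(D)$ of an oriented graph $D$ has the arcs of $D$ as
vertices, with an arc from $uv$ to $vw$ whenever $uv$ and $vw$ are arcs of $D$.
Let $\cL$ be the class of line digraphs of oriented forests. Taking line
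digraphs of Erd\H{o}s' graphs gives a second obstruction.

\begin{proposition}\label{prop:nec}
Let $\cF$ be a finite set of oriented graphs. If $\Forb(\cF)$ is $\chi$-bounded,
then $\cF$ contains an oriented forest and a member of $\cL$ (possibly the same
digraph).
\end{proposition}

The \emph{half digraph} $H_k$ has vertices $a_1,\dots,a_k,b_1,\dots,b_k$ and
arcs $a_ib_j$ for all $i\le j$. Its underlying graph is the \emph{half graph} of
order $k$. Our main result says that any further obstruction involves large
half digraphs.

\begin{theorem}\label{thm:main}
For all positive integers $k$ and $n$ there is an integer $c$ such that every
oriented graph with chromatic number more than $c$ contains, as an induced
subdigraph,
\begin{itemize}
\item[(i)] a tournament on $k$ vertices, or
\item[(ii)] the half digraph $H_k$, or
\item[(iii)] every oriented tree on $n$ vertices, or
\item[(iv)] the line digraph of every oriented tree on $n$ vertices.
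\end{itemize}
\end{theorem}

All four outcomes are needed. This is shown, respectively, by tournaments, by
the oriented graphs of Kierstead and Trotter, by oriented graphs of large girth,
and by the line digraphs of the latter.

\subsection{Finite sets of forbidden subdigraphs}

An oriented graph is \emph{one-way} if each of its vertices is a source or a
sink. Half digraphs and $DK_{n,n}$ are one-way, and their underlying graphs have
no induced $P_5$, the path on five vertices. Theorem~\ref{thm:main} gives a
converse to Proposition~\ref{prop:nec}, and we can say exactly which one-way
digraphs make this converse true.

\begin{theorem}\label{thm:criterion}
For a one-way oriented graph $H$, the following are equivalent.
\begin{itemize}
\item[(i)] The underlying graph of $H$ has no induced $P_5$.
\item[(ii)] For every finite set $\cF$ of oriented graphs with $H\in\cF$, the
class $\Forb(\cF)$ is $\chi$-bounded if and only if $\cF$ contains an oriented
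forest and a member of $\cL$.
\end{itemize}
\end{theorem}

Since $DK_{n,n}$ is the line digraph of an oriented star, this contains the
theorem of Kierstead and R\"odl. It also settles every finite set containing
$P^+(1,1,1)=H_2$ (Corollary~\ref{cor:P4}). For sets of oriented trees the answer
is particularly simple.

\begin{corollary}\label{cor:trees}
Let $k\ge 2$ and let $\mathcal D$ be a finite set of oriented forests. Then
$\Forb(H_k,\mathcal D)$ is $\chi$-bounded if and only if some member of
$\mathcal D$ is $P^+(1,1,1)$-free.
\end{corollary}

Aboulker et al.~\cite{ABB+18} found a tree none of whose orientations defines a
$\chi$-bounded class. This cannot happen once a half digraph is forbidden,
because orienting a tree away from a root creates no $P^+(1,1,1)$. In
particular, Conjecture~\ref{conj:GS} holds for the graphs with no induced half
graph of order $k$. This covers all edge-stable classes, and hence all
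set-defined classes.

The proof of Theorem~\ref{thm:main} uses model theory, and gives no explicit
value of $c$. Its tools are Shelah's local stability theory~\cite{She90,Pil96}
and the heirs and coheirs of Lascar and Poizat~\cite{LaPo79}. Stability was
linked to shift graphs by Halevi, Kaplan and Shelah~\cite{HKS22}. They consider
graphs of uncountable chromatic number whose whole theory satisfies a stability
assumption, and find subgraphs that need not be induced. We assume something
only about the adjacency relation, and we do not use their results.

\section{Definitions, notations and useful facts}\label{sec:def}

Oriented graphs have no loops, parallel arcs or opposite arcs. They are finite,
except in Section~\ref{sec:half}. Adjacency, connectivity, the chromatic number
$\chi$ and the clique number $\omega$ refer to the underlying graph. We write
$N(v)$, $N^+(v)$ and $N^-(v)$ for the sets of neighbours, out-neighbours and
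in-neighbours of $v$. An oriented graph is \emph{$F$-free} if it has no induced
copy of $F$, and its \emph{converse} is obtained by reversing all arcs. We omit
braces and union signs inside $\Forb$.

Deleting an arc of $D$ deletes the corresponding vertex of $L(D)$. Hence $\cL$
is closed under taking induced subdigraphs, and every member of $\cL$ is an
induced subdigraph of the line digraph of an oriented tree. Members of $\cL$ are
bipartite: properly $2$-colour the forest and give each arc the colour of its
tail.

\begin{proof}[Proof of Proposition~\ref{prop:nec}]
Let $g\ge 4$ exceed the order of every member of $\cF$. By~\cite{Erd59}, there
are oriented graphs $D$ with arbitrarily large chromatic number whose underlying
graph has girth at least $g$. If $\cF$ contains no forest, they are
triangle-free members of $\Forb(\cF)$.

Any set of fewer than $g$ vertices of $L(D)$ induces a member of $\cL$. So
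$L(D)$ is triangle-free, and it lies in $\Forb(\cF)$ if $\cF\cap\cL=\emptyset$.
Finally $\chi(D)\le 2^{\chi(L(D))}$, as is well known: given a proper colouring
of $L(D)$, colour each vertex of $D$ with the set of colours of the arcs leaving
it.
\end{proof}

\begin{proposition}\label{prop:forest}
An oriented forest belongs to $\cL$ if and only if it is $P^+(1,1,1)$-free.
\end{proposition}
\begin{proof}
In a line digraph, $a\ra b\la c\ra d$ implies $a\ra d$. This gives one
direction. Conversely, let $F$ be a $P^+(1,1,1)$-free oriented forest. We use
induction on its order. We may assume that $F$ has an arc and, by directional
duality, that it has a leaf $x$ with an in-neighbour $y$. Write $F-x=L(T)$ for a
forest $T$, and let $s$ be the head of the arc $y$ of $T$. If another arc $y'$
enters $s$ and some arc $z$ leaves $s$, then $y'\ra z\la y\ra x$ is an induced
path of $F$, which is impossible. If no arc leaves $s$, we can give $y$ a new
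head of its own without changing $L(T)$. So we may assume that $y$ is the only
arc entering $s$. Adding an arc from $s$ to a new vertex gives a forest with
line digraph $F$.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $H$ be a connected one-way oriented graph on $k$ vertices whose underlying
graph has no induced $P_5$. Then $H$ is an induced subdigraph of $H_k$.
\end{proposition}
\begin{proof}
We may assume $k\ge2$. The underlying graph is bipartite. If it had an induced
matching with two edges, these edges and a shortest path between them would form
an induced path on at least five vertices. So the out-neighbourhoods of the
sources form a chain. List the sources by decreasing out-neighbourhood, and
insert each sink after its last in-neighbour and before the next source. Map the
$i$th vertex of the list to $a_i$ if it is a source, and to $b_i$ otherwise.
\end{proof}

A \emph{ladder} of length $K$ consists of vertices $x_1,\dots,x_K,y_1,\dots,y_K$
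such that $x_i$ is adjacent to $y_j$ if and only if $i\le j$. A class is
\emph{edge-stable} if its ladders have bounded length.

\begin{proposition}\label{prop:ladder}
The $H_k$-free oriented graphs with clique number at most $\kappa$ form an
edge-stable class.
\end{proposition}
\begin{proof}
By Ramsey's theorem, a long enough ladder contains one of length $2k$ in which
the $x_i$ form a stable set, the $y_j$ form a stable set, and the edges $x_iy_j$
with $i<j$ are all oriented in the same way. The two sets are disjoint, since
every $x_i$ has a neighbour among the $y_j$. Then
$x_1,x_3,\dots,x_{2k-1}$ and $y_2,y_4,\dots,y_{2k}$ induce $H_k$ or its
converse, which is isomorphic to $H_k$.
\end{proof}

\section{Forbidding Half Digraphs}\label{sec:half}

There are finitely many pairs of oriented trees on $n$ vertices, so
Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:three}
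For every positive integer $k$ and all oriented trees $T$ and $T'$, the class
$\Forb(H_k,T,L(T'))$ is $\chi$-bounded.
\end{theorem}

Here is an outline of the proof. We pass to an infinite limit of
counterexamples, in which some adjacent vertices cannot be told apart by any
finite colouring. Each such edge gets two integer ranks, one for each end, which
measure how freely this end can move when the other is fixed. We take an edge
with the largest ranks. Then we glue copies of this edge, or of a complete
bipartite graph with the same ranks, along a tree and as freely as possible. We
show that an unwanted adjacency in the result leads to an edge with larger
ranks, or to an infinite clique.

\subsection{Reducing to a homogeneous digraph}

Suppose that Theorem~\ref{thm:three} fails. We may assume that $T$ has an arc.
Fix $m\ge |V(T')|$, and let $T''$ be obtained by attaching pendant arcs to the
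vertices of $T'$ until each of them has in-degree and out-degree $m$. Then
$L(T'')$ is a union of copies of $DK_{m,m}$, one for each vertex of $T'$. Two
copies meet exactly when the corresponding vertices are adjacent, and then they
share one vertex, which is a sink of one copy and a source of the other. In
particular $L(T'')$ is connected, and it contains $L(T')$ as an induced
subdigraph.

Take a sequence of oriented graphs in $\Forb(H_k,T,L(T'))$ with bounded clique
number and unbounded chromatic number. Let $D_0$ be their disjoint union and let
$V=V(D_0)$. Then $\chi(D_0)$ is infinite, the cliques and ladders of $D_0$ have
bounded size, and $D_0$ is $T$-free and $L(T'')$-free.

Let $M$ be the first-order structure on $V$ with a symbol for every relation
$R\subseteq V^n$ and every function $f:V^n\to V$. Let $\MM$ be a
$\lambda$-saturated, strongly $\lambda$-homogeneous elementary extension of $M$,
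where $\lambda>2^{\aleph_0}$ (see~\cite{She90}). All tuples below are finite. We
use only the following properties.
\begin{itemize}
\item[(M1)] $M$ and $\MM$ satisfy the same first-order sentences.
\item[(M2)] Consider a set of formulas involving, in total, finitely many free
variables and finitely many parameters from $\MM$. If each finite subset has a
solution in $\MM$, then so does the whole set.
\item[(M3)] If two tuples satisfy the same formulas without parameters, then
they are \emph{conjugate}, that is, an automorphism of $\MM$ maps one to the
other.
\end{itemize}
The arc relation of $D_0$ defines an oriented graph $D$ on $\MM$, and from now on
a \emph{vertex} is an element of $\MM$. By (M1), the cliques and ladders of $D$
have bounded size, and $D$ is $T$-free and $L(T'')$-free.

\subsection{Preliminaries}

The lemmas of the first three paragraphs are essentially standard. We prove them
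in the form that we need.

\paragraph{Closures.}
For a tuple $a$ of length $n$, let $\cl a=\{f(a)\mid f:V^n\to V\}$, and let
$\Aut_a$ be the group of automorphisms of $\MM$ fixing $a$. This group fixes
every element of $\cl a$.

\begin{lemma}\label{lem:cl}
Let $a$ be a tuple and let $x,y$ be vertices.
\begin{itemize}
\item[(i)] If a formula with parameters in $\cl a$ has a solution, then it has
one in $\cl a$.
\item[(ii)] If the orbit of $x$ under $\Aut_a$ is finite, then $x\in\cl a$.
\item[(iii)] If $x$ and $y$ are conjugate and $y\in\cl x$, then $x=y$.
\item[(iv)] Some two adjacent vertices are conjugate.
\end{itemize}
\end{lemma}
\begin{proof}
(i) In $M$, choose a solution as a function of the parameters whenever one
exists. Then apply (M1).

(ii) One of the relations is a linear order, so the orbit is $\{x\}$. By (M2)
and (M3), some formula with parameters $a$ has $x$ as its only solution. Now
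apply (i).

(iii) Write $y=f(x)$. Consider the graph on $V$ with an edge $vf(v)$ whenever
$f(v)\ne v$. Its finite subgraphs are $2$-degenerate, so it is
$3$-colourable~\cite{dBE51}. The colour classes are relations of $M$. If
$x\ne y$, then $x$ and $y$ lie in different classes by (M1), so they are not
conjugate.

(iv) Finitely many formulas in one variable partition $V$ into finitely many
classes. Since $\chi(D_0)$ is infinite, one class contains an edge. Now apply
(M2) and (M3).
\end{proof}

\paragraph{Limits of neighbourhoods.}
A vertex $x$ \emph{agrees} with a set $t\subseteq\MM$ \emph{on} $C$ if
$N(x)\cap C=t\cap C$. The set $t$ is a \emph{limit} if for every finite $C$,
some vertex agrees with $t$ on $C$. The limits form a compact space $\cS$, namely
the closure of $\{N(x)\mid x\in\MM\}$ in the product space $\{0,1\}^{\MM}$. In
model-theoretic terms, $\cS$ is the space of types of the adjacency formula over
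$\MM$. This formula is stable, because ladders have bounded length, so the
following theorem applies.

\begin{theorem}[Shelah~\cite{She90}; see {\cite[Chapter 1, Sections 2 and 3]{Pil96}}]
\label{thm:shelah}
Every limit is a Boolean combination of finitely many neighbourhoods $N(c)$ with
$c\in\MM$, and the space $\cS$ has finite Cantor--Bendixson rank.
\end{theorem}

The second assertion means that $\cS$ becomes empty after finitely many rounds of
deleting all isolated points. The \emph{rank} $\rho(t)$ is the number of rounds
that $t$ survives. Thus ranks are bounded integers, and automorphisms preserve
them. A non-empty closed subset of $\cS$ has only finitely many members of
maximum rank, since an accumulation point of such members would have a larger
rank.

A \emph{code} of a limit $t$ is a vertex $\ell$ such that an automorphism fixes
$\ell$ if and only if it maps $t$ onto itself. Codes exist. Indeed, write $t$ as
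a Boolean combination of $N(c_1),\dots,N(c_n)$. Choose $g:V^n\to V$ so that two
tuples have the same image exactly when this combination gives the same set for
both. Then $g(c_1,\dots,c_n)$ is a code of $t$. By Lemma~\ref{lem:cl}\,(ii), all
codes of $t$ have the same closure. \emph{Whenever a limit is used as a
parameter, or is said to belong to a closure, it stands for one of its codes.}
Thus $t\in\cl a$ if and only if $\Aut_a$ preserves $t$. By
Lemma~\ref{lem:cl}\,(i), the vertices $c_i$ can be chosen in $\cl t$. Since
adjacency is symmetric, we get:
\begin{equation}\label{eq:def}
\begin{gathered}
\text{there is a finite $C\subseteq\cl t$ such that}\\
\text{whether a vertex $x$ belongs to $t$ depends only on $N(x)\cap C$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:self}
If a vertex $v$ agrees with a limit $t$ on $\cl t$, then $v\notin t$.
\end{lemma}
\begin{proof}
Suppose $v\in t$ and take $C$ as in \eqref{eq:def}. Every vertex that agrees with
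$t$ on $C$ belongs to $t$. Choose $x_1,x_2,\dots$ so that $x_i$ agrees with $t$ on
$C\cup\{x_1,\dots,x_{i-1}\}$. These vertices form an infinite clique, a
contradiction.
\end{proof}

For a vertex $v$ and a tuple $a$, let $K(v/a)$ be the closure in $\cS$ of
$\{N(\sigma(v))\mid\sigma\in\Aut_a\}$.

\begin{lemma}\label{lem:port}
The set $K(v/a)$ has a unique member of maximum rank. It is also the unique
member preserved by $\Aut_a$, and $v$ agrees with it on $\cl a$.
\end{lemma}
\begin{proof}
The members of maximum rank form a finite set, which $\Aut_a$ permutes. By
Lemma~\ref{lem:cl}\,(ii), applied to codes, each of them is preserved by
$\Aut_a$. Since $\Aut_a$ fixes $\cl a$ pointwise, $v$ agrees on $\cl a$ with every
member of $K(v/a)$. Finally, a limit preserved by $\Aut_a$ is defined by a formula
with parameters in $\cl a$, by \eqref{eq:def}. So two distinct such limits differ
on $\cl a$ by Lemma~\ref{lem:cl}\,(i), and they cannot both be in $K(v/a)$.
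\end{proof}

We denote this member by $P(v/a)$ and its rank by $\rho(v/a)$. One may think of it
as the neighbourhood of a generic vertex of the orbit of $v$ under $\Aut_a$. Note
that $P(v/a)\in\cl a$. For every tuple $c$ we have $K(v/a,c)\subseteq K(v/a)$, and
therefore
\begin{equation}\label{eq:mono}
\rho(v/a)\ge\rho(v/a,c),\quad\text{with equality only if } P(v/a)=P(v/a,c).
\end{equation}
For the same reason, if $P(v/a,c)\in\cl a$, then $P(v/a)=P(v/a,c)$.

\paragraph{Free tuples.}
A tuple $b$ is \emph{free from $c$ over $a$} if every formula with parameters
$a,c$ that is satisfied by $b$ is also satisfied by a tuple of elements of
$\cl a$. (Its type is then a coheir in the sense of~\cite{LaPo79}.) This property
is preserved if we delete entries of $b$ or $c$, or move entries from $c$ to $a$.

\begin{lemma}\label{lem:free}
Let $a,b,c$ be tuples and let $v$ be a vertex.
\begin{itemize}
\item[(i)] Some image of $b$ under $\Aut_a$ is free from $c$ over $a$.
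\item[(ii)] If $b$ is free from $c$ over $a$, then $\cl{a,b}\cap\cl{a,c}=\cl a$.
\item[(iii)] If $v$ is free from $c$ over $a$, or $c$ is free from $v$ over $a$,
then $P(v/a,c)=P(v/a)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Consider the formulas with parameters $a$ satisfied by $b$. By
Lemma~\ref{lem:cl}\,(i), their sets of solutions in $\cl a$ have the finite
intersection property, so they belong to an ultrafilter $\mathcal U$. By (M2),
some tuple $b'$ satisfies every formula with parameters $a,c$ whose set of
solutions in $\cl a$ is in $\mathcal U$. Then $b'$ is free from $c$ over $a$, and
it is an image of $b$ under $\Aut_a$ by (M3).

(ii) If $f(a,b)=g(a,c)$, then the same equation holds with $b$ replaced by a tuple
from $\cl a$. So $g(a,c)\in\cl a$.

(iii) Suppose first that $v$ is free from $c$ over $a$. Take an ultrafilter
$\mathcal U$ on $\cl a$ that contains the set of solutions of each formula with
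parameters $a,c$ satisfied by $v$. Let $t$ be the limit of $N(x)$ along
$\mathcal U$. By (M2) and (M3), we have $t\in K(v/a,c)\subseteq K(v/a)$. The group
$\Aut_a$ fixes $\cl a$ pointwise, so it preserves $t$. By Lemma~\ref{lem:port},
$t=P(v/a,c)=P(v/a)$.

Suppose now that $c$ is free from $v$ over $a$, and let $t=P(v/a)$. It suffices to
show that $t\in K(v/a,c)$. If not, then (M2) and (M3) give a formula $\theta$ and
an integer $n$ such that the following holds for $y=c$:
\begin{quote}
$\theta(v,a,y)$ is true, and there is a set $C$ of at most $n$ vertices such that
no solution $x$ of $\theta(x,a,y)$ agrees with $t$ on $C$.
\end{quote}
By \eqref{eq:def}, this is a formula in $y$ with parameters $a,v$. So it holds for
some tuple $c_0$ from $\cl a$. Every image $x$ of $v$ under $\Aut_a$ satisfies
$\theta(x,a,c_0)$. Hence $t\notin K(v/a)$, a contradiction.
\end{proof}

\paragraph{The constants.}
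The following objects are fixed for the rest of the proof.
\begin{itemize}
\item $X$ is an orbit of vertices, under all automorphisms of $\MM$, that contains
two adjacent vertices. It exists by Lemma~\ref{lem:cl}\,(iv).
\item For adjacent $u,v\in X$, list $\rho(u/v)$ and $\rho(v/u)$ in non-decreasing
order. We let $(r,R)$ be the lexicographically largest pair obtained in this way.
\item $u_0$ and $v_0$ are adjacent vertices of $X$ that attain $(r,R)$.
\end{itemize}
In particular,
\begin{equation}\label{eq:max}
\min\{\rho(u/v),\rho(v/u)\}\le r\quad\text{for all adjacent $u,v\in X$.}
\end{equation}

\paragraph{The tools.}
A \emph{port} is a limit of the form $t=P(v/a)$ with $v\in X$. In this case also
$t=P(v/t)$, since $\Aut_a\subseteq\Aut_t$. An ordered pair $(t,s)$ of ports is
\emph{linked} if every vertex that agrees with $t$ on $\cl s$ belongs to $s$. Our
first tool turns a linked pair into an edge of large ranks.

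\begin{lemma}\label{lem:link}
Let $(t,s)$ be a linked pair. There are adjacent $x,y\in X$ with $x\in s$,
$P(x/t)=t$ and $P(y/s)=s$, such that
\begin{itemize}
\item $\rho(x/y)\ge\rho(t)$, with equality only if $t\in\cl y\cap\cl s$;
\item $\rho(y/x)\ge\rho(s)$, with equality only if $s\in\cl x\cap\cl t$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $x,y\in X$ with $P(x/t)=t$ and $P(y/s)=s$. By Lemma~\ref{lem:free}\,(i), we
may assume that $x$ is free from $s$ over $t$, and then that $y$ is free from
$(t,x)$ over $s$. In particular $y$ is free from $x$ over $(t,s)$.
Lemma~\ref{lem:free}\,(iii) gives
\[
P(x/t,s,y)=P(x/t,s)=t\qquad\text{and}\qquad P(y/s,t,x)=s.
\]
So $x$ agrees with $t$ on $\cl s$, and hence $x\in s$. Also $y$ agrees with $s$ on
$\{x\}$, so $x$ and $y$ are adjacent.

The two inequalities follow from \eqref{eq:mono}. If the first is an equality,
then $t=P(x/y)\in\cl y$, and so $t\in\cl s$ by Lemma~\ref{lem:free}\,(ii). If the
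second is an equality, then $s=P(y/x)\in\cl x$, and so $s\in\cl t$ by the same
lemma.
\end{proof}

The second tool describes what can go wrong in a free gluing. A \emph{block} is a
tuple $B$ of at least two distinct vertices of $X$ such that
\[
z\notin\cl v\quad\text{and}\quad\rho(z/v)\ge r\qquad
\text{for all distinct $v,z\in B$.}
\]
A \emph{$B$-tree} is a sequence $B_1,\dots,B_N$ of conjugates of $B$ such that for
each $i\ge2$, the tuple $B_i$ contains a vertex $q_i$ of
$U_{i-1}=B_1\cup\dots\cup B_{i-1}$ and is free from $U_{i-1}$ over $q_i$. By
Lemma~\ref{lem:free}\,(ii), $q_i$ is the only vertex of $B_i$ in $U_{i-1}$. Since
$X$ is an orbit, Lemma~\ref{lem:free}\,(i) shows that a $B$-tree can always be
extended by one more block. Moreover, we may prescribe both the vertex
$q_{N+1}\in U_N$ and its position in the tuple $B_{N+1}$.

\begin{lemma}\label{lem:chord}
Suppose that two vertices of a $B$-tree are adjacent but lie in no common $B_i$.
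Then there are distinct vertices $c,v,z$ and indices $i\ne j$ such that
$c,v\in B_i$, $v,z\in B_j$, and $P(z/v)\in\cl c$.
\end{lemma}
\begin{proof}
Let $G$ be the union of the complete graphs on $B_1,\dots,B_N$. We say that $c$
\emph{separates} two other vertices if they lie in different components of $G-c$.
We prove two claims by induction on $N$. Both are vacuous if $N=1$. For $N\ge2$,
put $q=q_N$, and call the vertices of $U_{N-1}$ \emph{old} and the others
\emph{new}. A separating vertex is always old, and two new vertices are never
separated. The case where all the vertices concerned are old is covered by the
induction hypothesis.

\begin{claim}\label{cl:meet}
If $c$ separates $v$ from $w$, then $\cl v\cap\cl w\subseteq\cl c$.
\end{claim}
\begin{subproof}
We may assume that $w$ is new and $v$ is old. Then
$\cl v\cap\cl w\subseteq\cl q$ by Lemma~\ref{lem:free}\,(ii). If $c=q$, we are
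done. Otherwise $c$ separates $v$ from $q$, and $\cl v\cap\cl q\subseteq\cl c$ by
induction.
\end{subproof}

\begin{claim}\label{cl:port}
If $v$ and $z$ lie in a common $B_i$ and $v$ separates $z$ from $w$, then
$P(z/v,w)=P(z/v)$.
\end{claim}
\begin{subproof}
If $z$ is new, then $v=q$ and $w$ is old, so $z$ is free from $w$ over $v$. If $w$
is new and $v=q$, then $w$ is free from $z$ over $v$. In both cases
Lemma~\ref{lem:free}\,(iii) applies. Finally suppose that $w$ is new and $v\ne q$.
Then $v$ separates $z$ from $q$, so $P(z/v,q)=P(z/v)$ by induction. As $w$ is free
from $z$ over $(v,q)$, we get $P(z/v,q,w)=P(z/v)$. This limit belongs to $\cl v$,
so it equals $P(z/v,w)$.
\end{subproof}

Let $w$ and $z$ be the two given vertices. By \eqref{eq:max}, we may assume that
$\rho(z/w)\le r$. A shortest path from $w$ to $z$ in $G$ has at least three
vertices. Let $c,v,z$ be the last three. Consecutive edges of this path lie in
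different blocks, and each inner vertex separates the earlier vertices from the
later ones. By Claim~\ref{cl:port} and \eqref{eq:mono},
\[
r\ge\rho(z/w)\ge\rho(z/v,w)=\rho(z/v)\ge r.
\]
So equality holds throughout, and $P(z/v)=P(z/w)$. This limit belongs to
$\cl v\cap\cl w$. Hence it belongs to $\cl c$, either because $c=w$ or by
Claim~\ref{cl:meet}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:three}}

We obtain a contradiction in each of two cases.

\medskip
\noindent\textbf{Case 1:} There is no linked pair whose two ranks are $r$ and $R$,
in either order.
\smallskip

By Lemma~\ref{lem:cl}\,(iii), $B=(u_0,v_0)$ is a block. Adding the arcs of $T$ one
at a time, we build a $B$-tree whose blocks are the arcs of a copy of $T$. This
copy is not induced, since $D$ is $T$-free. By Lemma~\ref{lem:chord}, it contains
a path $(c,v,z)$ with $P(z/v)\in\cl c$. Put
\[
t=P(v/c)\qquad\text{and}\qquad s=P(z/v).
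\]
The vertex $z$ is adjacent to $v$ and agrees with $s$ on $\cl v$, so $v\in s$.
Moreover $v$ agrees with $t$ on $\cl c$, which contains $\cl s$. By
\eqref{eq:def}, the pair $(t,s)$ is linked.

Suppose that the two arcs of the path both enter $v$ or both leave $v$. Then
$(v,z)$ is conjugate to $(v,c)$, so $\rho(s)=\rho(c/v)$ and $\rho(t)=\rho(v/c)$.
These are $r$ and $R$ in some order, contrary to the assumption of Case~1.

Hence the path is directed, and some automorphism $\sigma$ maps $(c,v)$ to
$(v,z)$. Then $s=\sigma(t)$ and $\rho(s)=\rho(t)\ge r$. Apply
Lemma~\ref{lem:link} to $(t,s)$. By \eqref{eq:max}, one of its two inequalities is
an equality, so $t\in\cl s$ or $s\in\cl t$. Let $\ell$ be a code of $t$. Then
$\sigma(\ell)$ is a code of $s$, and Lemma~\ref{lem:cl}\,(iii) gives
$\sigma(\ell)=\ell$. Thus $s=t$. Now $v$ belongs to $t$ and agrees with $t$ on
$\cl t$, which contradicts Lemma~\ref{lem:self}.

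\medskip
\noindent\textbf{Case 2:} Some linked pair $(t,s)$ has ranks $r$ and $R$, in some
order.
\smallskip

Take $x$ and $y$ from Lemma~\ref{lem:link}. By the choice of $(r,R)$, both
inequalities of that lemma are equalities. So, if $\ell$ is a code of $t$, then
\[
\cl\ell=\cl t=\cl s\subseteq\cl x\cap\cl y.
\]
Let $n$ be large. By Lemma~\ref{lem:free}\,(i), we can choose successively images
$x_1,\dots,x_n$ of $x$ and images $y_1,\dots,y_n$ of $y$ under $\Aut_\ell$, each
free over $\ell$ from all the earlier ones. For all $i$ and $j$ we have
$\ell\in\cl{x_i}\cap\cl{y_j}$ and
\begin{equation}\label{eq:sides}
x_i\in s,\qquad P(x_i/\ell)=t,\qquad P(y_j/\ell)=s.
\end{equation}
Let $v$ and $z$ be two different terms of this sequence. One is free from the
other over $\ell$. Since $\ell\in\cl v\cap\cl z$, Lemma~\ref{lem:free} gives
\begin{equation}\label{eq:block}
\cl v\cap\cl z=\cl\ell\qquad\text{and}\qquad P(z/v)=P(z/\ell)\in\{t,s\}.
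\end{equation}
In particular $P(y_j/x_i)=s$ contains $x_i$, so every $x_i$ is adjacent to every
$y_j$. No term of the sequence lies in $\cl\ell$, for it would then lie in the
closure of an adjacent term, contrary to Lemma~\ref{lem:cl}\,(iii). By
\eqref{eq:block}, the terms are therefore distinct, and they form a block.

As $n$ is large and cliques have bounded size, Ramsey's theorem lets us keep $m$
of the $x_i$ and $m$ of the $y_j$ so that they induce $DK_{m,m}$. Let $B$ be the
resulting block. Adding one block for each vertex of $T'$, we build a $B$-tree
whose blocks are the copies of $DK_{m,m}$ in a copy of $L(T'')$. This copy is not
induced, since $D$ is $L(T'')$-free. By Lemma~\ref{lem:chord}, there are two
different blocks $\sigma(B)$ and $\tau(B)$ of the $B$-tree, where $\sigma$ and
$\tau$ are automorphisms, and distinct vertices $c,v,z$ such that
\[
c,v\in\sigma(B),\qquad v,z\in\tau(B),\qquad P(z/v)\in\cl c.
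\]
By \eqref{eq:block}, $P(z/v)$ is $\tau(t)$ or $\tau(s)$, and each of these has the
same closure as $\tau(\ell)$. Using \eqref{eq:block} again,
\[
\tau(\ell)\in\cl c\cap\cl v=\cl{\sigma(\ell)}.
\]
By Lemma~\ref{lem:cl}\,(iii), $\tau(\ell)=\sigma(\ell)$. Hence $\tau(s)=\sigma(s)$;
call this limit $s'$.

The vertex $v$ is a sink in one of the two blocks and a source in the other. So it
is the image of some $x_i$ under one of $\sigma,\tau$, and the image of some $y_j$
under the other. By \eqref{eq:sides}, the first fact gives $v\in s'$, and the
second shows that $v$ agrees with $s'$ on $\cl{s'}$. This contradicts
Lemma~\ref{lem:self}, and completes the proof of Theorems~\ref{thm:three}
and~\ref{thm:main}. \qed

\section{Forbidding One-Way Digraphs}\label{sec:oneway}

In this section we prove Theorem~\ref{thm:criterion} and its corollaries.

\subsection{One-way digraphs with no induced $P_5$}

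\begin{proof}[Proof of Theorem~\ref{thm:criterion}, (i) implies (ii)]
One direction of (ii) is Proposition~\ref{prop:nec}. For the other, suppose that
$\cF$ contains $H$, an oriented forest and a member of $\cL$. Then there are
oriented trees $T$ and $T'$ with $\Forb(\cF)\subseteq\Forb(T,L(T'))$. Let
$k=|V(H)|$ and let $C_1,\dots,C_p$ be the components of $H$. By
Proposition~\ref{prop:chain}, each $C_i$ is an induced subdigraph of $H_k$.

We bound the chromatic number of $D\in\Forb(\cF)$ by induction on $\omega(D)$. By
induction, every neighbourhood in $D$ has chromatic number at most some constant
$\gamma$. For $i=1,2,\dots$ in turn, find an induced copy of $C_i$ in what remains
of $D$, and delete it together with all its neighbours. Since $D$ is $H$-free,
this fails for some $i\le p$. The deleted vertices can be coloured with
$k(\gamma+1)$ colours. The remaining digraph is $C_i$-free, so it lies in
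$\Forb(H_k,T,L(T'))$, and Theorem~\ref{thm:three} bounds its chromatic number.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
For $k\ge2$, the digraph $H_k$ has an induced $P^+(1,1,1)$, so it is not in $\cL$.
The result follows from the implication just proved and
Proposition~\ref{prop:forest}.
\end{proof}

\subsection{One-way digraphs with an induced $P_5$}

There are two one-way orientations of $P_5$: the path $A$ given by $\ra\la\ra\la$,
and its converse. Let $Q$ be the path $\la\la\ra\ra$. The next construction is a
variant of the shift graph in which the sequences have different lengths.

\begin{proposition}\label{prop:prefix}
There are triangle-free oriented graphs in $\Forb(A,Q)$ with arbitrarily large
chromatic number.
\end{proposition}
\begin{proof}
Fix $m\ge2$ and a large integer $n$. The vertices are the increasing sequences in
$\{1,\dots,n\}$ of length between $2$ and $m+1$. Put $u\ra v$ if $v$ is a prefix
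of the sequence obtained from $u$ by deleting its first term. First terms
increase along arcs, so this is an acyclic oriented graph. All out-neighbours of a
vertex have the same first term, so they form a stable set. Hence there is no
triangle.

Let $v$ and $v'$ be two out-neighbours of the same vertex. One is a prefix of the
other, say $v$ is a prefix of $v'$. Then $N^-(v')\subseteq N^-(v)$ and
$N^+(v)\subseteq N^+(v')$. The first inclusion rules out an induced $A$, and the
second rules out an induced $Q$.

Consider a colouring with $m-1$ colours. If $n$ is large enough, Ramsey's theorem
gives integers $x_1<\dots<x_{m+1}$ such that the colour of a sequence of these
integers depends only on its length. Two lengths $j<i$ have the same colour. Since
$(x_1,\dots,x_i)\ra(x_2,\dots,x_{j+1})$, the colouring is not proper.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}, (ii) implies (i)]
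Suppose that (i) fails. By directional duality, we may assume that $H$ has an
induced $A$. By Proposition~\ref{prop:prefix}, $\Forb(H,Q)$ is not $\chi$-bounded.
But $Q$ is a forest, and $Q\in\cL$ by Proposition~\ref{prop:forest}. So (ii) fails.
\end{proof}

\subsection{Forbidding an orientation of $P_4$}

Aboulker et al.~\cite{ABB+18} considered the sets consisting of orientations of
$P_4$. We can now allow arbitrary further members.

\begin{corollary}\label{cor:P4}
Let $\cF$ be a finite set of oriented graphs containing an orientation of $P_4$
other than $P^+(3)$. Then $\Forb(\cF)$ is $\chi$-bounded if and only if $\cF$
contains a member of $\cL$.
\end{corollary}
\begin{proof}
If $\cF$ contains $P^+(1,1,1)$, apply Theorem~\ref{thm:criterion} with
$H=P^+(1,1,1)$, which is a forest. Otherwise $\cF$ contains $\ra\ra\la$ or its
converse. These two paths are in $\cL$, and Chudnovsky, Scott and
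Seymour~\cite{CSS19} proved that forbidding either of them gives a $\chi$-bounded
class.
\end{proof}

For example, $\Forb(P^+(1,1,1),T)$ is $\chi$-bounded for every tree $T$ oriented
away from a root. The case $T=P^+(3)$ was deduced in~\cite{ABB+18} from the
$\chi$-boundedness of graphs with no odd hole.

\section{Concluding Remarks}

Our results do not settle Conjecture~\ref{conj:GS}, nor the problem
of~\cite{ABB+18} for all finite sets. They show that the remaining difficulty lies
entirely in classes that contain arbitrarily large half graphs. There the proof
breaks down at Theorem~\ref{thm:shelah}, and the examples of~\cite{KiTr92} and of
Proposition~\ref{prop:prefix} show that the answer must change too. We suggest the
following oriented form of Conjecture~\ref{conj:GS}. By
Corollary~\ref{cor:trees}, it holds when a half digraph is also forbidden.

\begin{conjecture}
Let $T$ be a rooted tree. Let $T^+$ and $T^-$ be its orientations away from the
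root and towards the root, and let $T^\pm$ be a one-way orientation of $T$. Then
$\Forb(T^+,T^-,T^\pm)$ is $\chi$-bounded.
\end{conjecture}

It would also be interesting to have a finite proof of Theorem~\ref{thm:main},
with an explicit value of $c$.

\end{document}
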